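# Entropy and informational variance classify finitary isomorphism below the first moment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two mixing finite-state Markov chains with the same entropy and the same informational variance are finitarily isomorphic with coding radius tails $n^{-1+o(1)}$ in both directions. Equal entropy alone gives $n^{-1/2+o(1)}$. With theorems of Harvey–Peres and Schmidt, this classifies finite-alphabet Bernoulli shifts up to finitary isomorphism with finite $\theta$-th moments, for every $\theta>0$. It also gives a negative answer to the question of Harvey and Peres on higher moments of the information function.

## 1. Introduction

The *coding radius* $N_\varphi(x)$ of a factor map $\varphi$ is the least $n$ such that $x_{[-n,n]}$ almost surely determines $\varphi(x)_0$. The map is *finitary* if $N_\varphi<\infty$ a.s. Call two processes *$\theta$-isomorphic* if some isomorphism between them has $\mathbf E N_\varphi^\theta<\infty$ and $\mathbf E N_{\varphi^{-1}}^\theta<\infty$.

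A *mixing Markov chain* is a stationary, irreducible, aperiodic chain on a finite set. This includes the Bernoulli shifts $B(p)$. Write $h$ for its entropy and
$$\sigma^2=\lim_{n\to\infty} n^{-1}\operatorname{Var}\big(-\log \mathbf P(X_1,\dots,X_n)\big)$$
for its *informational variance*. Here and below, $\mathbf P(Z)$ denotes the probability of the observed value of $Z$.

### Previous results

- Keane and Smorodinsky [KS1, KS2] proved that mixing Markov chains of equal entropy are finitarily isomorphic.
- Following Parry [P], Schmidt [S] proved that $B(p)$ and $B(q)$ are $1$-isomorphic only if $p$ is a permutation of $q$.
- Harvey and Peres [HP, Theorem 1 and §6] proved that a factor map with $\mathbf E N^{1/2}<\infty$ between Markov chains of equal entropy forces equal informational variances. For each $\theta<1$ they also constructed special pairs of distinct $\theta$-isomorphic Bernoulli shifts. In these pairs, more and more moments of the information agree as $\theta\to1$.
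- Gabor showed that Bernoulli shifts of equal entropy are $\theta$-isomorphic for all $\theta<1/2$. This is reported in the introduction of [G], which extends the Harvey–Peres obstruction to $\mathbb Z^d$.

This left the range $1/2\le\theta<1$. Harvey and Peres [HP, §7] asked whether it contains infinitely many further obstructions: for $k>2$ and $h(p)=h(q)$, does a factor map with $\mathbf E N^{1-1/k}<\infty$ force $\sum p_i(\log p_i)^k=\sum q_j(\log q_j)^k$?

### New results

We show that there are no further obstructions of any kind.

**Theorem 1.** *Let $X$ and $Y$ be mixing Markov chains of equal entropy.*

*(a) There are an isomorphism $\varphi:X\to Y$ and a constant $C$ such that both $N=N_\varphi$ and $N=N_{\varphi^{-1}}$ satisfy*
$$\mathbf P(N>n)\le n^{-1/2}e^{C\sqrt{\log n}}\qquad(n\ge2).$$

*(b) If the informational variances are also equal, there is an isomorphism for which both radii satisfy*
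$$\mathbf P(N>n)\le n^{-1}e^{C\sqrt{\log n}}\qquad(n\ge2).$$

Part (b) is the main result, and is new already for Bernoulli shifts. Part (a) comes out of the same proof and gives a quantitative version of Gabor's theorem for Markov chains. Combining Theorem 1 with the quoted necessary conditions gives the classification.

**Corollary 2.** *Let $p,q$ be finite probability vectors with positive entries. Then $B(p)$ and $B(q)$ are $\theta$-isomorphic if and only if the following condition holds.*

| Range | Condition |
|---|---|
| $0<\theta<1/2$ | $h(p)=h(q)$ |
| $1/2\le\theta<1$ | $h(p)=h(q)$ and $\sigma_p^2=\sigma_q^2$ |
| $\theta\ge1$ | $p$ is a permutation of $q$ |

*The first two lines hold for all mixing Markov chains.*

In particular, both exponents in Theorem 1 are optimal. We do not determine the optimal subpolynomial factors.

**Corollary 3.** *The Harvey–Peres question has a negative answer for every $k\ge3$.*

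*Proof.* Let $p$ have one entry $1/4$ and twelve entries $1/16$. Let $q$ have six entries $1/8$ and eight entries $1/32$. Then
$$\sum q_j(-\log_2q_j)^k-\sum p_i(-\log_2p_i)^k=\tfrac14\,(5^k-3\cdot4^k+3\cdot3^k-2^k).$$
This third difference vanishes for $k\le2$ and is positive for $k\ge3$. Apply Theorem 1(b). ∎

### Method

Sections 3–5 show how to turn a suitable joining into an isomorphism. The joining must nearly conserve information on each block of a hierarchy. The conversion uses a reversible stack, in the spirit of arithmetic and bits-back coding [HvC], together with interval sampling [HH]. Passing bits through a marker hierarchy goes back to [HHPR].

Section 6, the main step, builds the joining. Equality of two moments makes the mismatch between the two laws a third difference. We pass this mismatch to larger and larger groups of coins, and each time it is cancelled with high probability. On a group of $n$ coins it has amplitude about $n$ and varies on scale $\sqrt n$. Cancelling it therefore moves only about $n/(\sqrt n)^2$ units of information, up to subpolynomial factors. Parenthesis matching identifies locally the few coins that can change.

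Section 7 reduces Markov chains to this setting.

## 2. Tame isomorphisms

Put $(r,\alpha)=(1,\frac12)$ for part (a) and $(r,\alpha)=(2,0)$ for part (b). Let $g(n)=e^{\sqrt{\log n}}$. An event depending on $n$ has *overwhelming probability* if it fails with probability $O(n^{-D})$ for every $D$. All alphabets are countable.

Moment bounds behave badly under composition, so we use a stronger property. For a subset $U$ of an integer interval $I$, define
$$\operatorname{cost}(U,I)=|U|+\sum_J|J|^\alpha,$$
where $J$ runs over the maximal nonempty intervals of $I\setminus U$. Cost is increasing in $U$ and subadditive under concatenation of intervals.

Given a stationary joining of $X$ and $Y$, let $U(I)$ be the set of $i\in I$ for which the conditional law of $Y_i$ given $X_I$ is not a point mass. The joining is **tame** if, for some $C$, with overwhelming probability
$$\operatorname{cost}(U(I),I)\le g(n)^C|I|^\alpha\quad\text{for all intervals } I\subset[-n,n],$$
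and the same holds with $X$ and $Y$ interchanged.

**Lemma 4.** *A tame joining is a finitary isomorphism whose two radii satisfy $\mathbf P(N>n)\le n^{\alpha-1}g(n)^{C'}$. Compositions of tame isomorphisms are tame. An isomorphism whose two radii have exponential tails is tame.*

*Proof.* By stationarity, the probability that $X_{[-2n,2n]}$ does not determine $Y_0$ is at most $\mathbf E|U([-n,n])|/(2n+1)$. This gives the first claim.

For a composition, $U_{\psi\varphi}(I)\subset U_\varphi(I)\cup\bigcup_JU_\psi(J)$, where $J$ runs over the maximal intervals of $I\setminus U_\varphi(I)$. The cost is therefore at most $g(n)^C\operatorname{cost}(U_\varphi(I),I)$.

In the last case, with overwhelming probability all radii at sites of $[-n,n]$ are at most $\log^2n$. ∎

A **kit** consists of the following independent variables:

- four fair *tree bits*;
- $R$ fair *register bits*, where $R$ is an absolute constant chosen below;
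- if $r=2$, a *hard coin* and a *soft coin*, each equal to $1$ with probability $\rho\in(0,\frac12)$ and to $0$ otherwise.

The *information* of a law $\mu$ is the random variable $-\log\mu(x)$, where $x\sim\mu$.

**Proposition 5.** *Let $c$ be a countable-valued random label. For each value of $c$, let $\mu_c,\nu_c$ be finite laws whose informations have the same first $r$ moments. Suppose that the largest value of these two informations, as a function of $c$, has an exponential moment.*

*Consider two i.i.d. processes whose symbol consists of a label $c$, an independent kit, and a "filler". The filler has law $\mu_c$ in the first process and $\nu_c$ in the second. Then there is a tame isomorphism between them that preserves the labels.*

Sections 3–6 prove this. The labels and tree bits will be copied unchanged, and we call them the *environment*.

## 3. Blocks and slots

Put
$$n_k=4^{k^2},\qquad M_k=n_k/n_{k-1}=2^{4k-2}.$$
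Note that $2^{O(k)}\le g(n)^{O(1)}$ whenever $n_k\le 2n+1$.

**Lemma 6.** *The tree bits equivariantly determine nested partitions of $\mathbb Z$ into intervals, called blocks, with the following properties.*

1. *Level-$0$ blocks are single sites, and level-$k$ blocks have length in $[n_k,3n_k]$.*
2. *With overwhelming probability, every interval $I\subset[-n,n]$ is a disjoint union of $g(n)^{O(1)}$ blocks, each of which can be identified, with all its sub-blocks, from the tree bits in $I$.*

*Proof.* Suppose level $k-1$ is built. Each of its blocks reads its leftmost $4k-2$ unread tree bits, and is marked if they are all $1$. There are enough bits because $\sum_{k\ge1}(4k-2)/n_{k-1}<4$. Given the lower levels, the marks are independent with probability $1/M_k$.

Cut before every marked block that is followed by $M_k-1$ unmarked blocks. Each stretch between cuts has length at least $n_k$. Group its blocks from the left, closing a group once its length reaches $n_k$, and attach any leftover to the last group. These groups are the level-$k$ blocks. Their lengths are less than $2n_k+3n_{k-1}\le3n_k$.

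Any $2M_k$ consecutive blocks contain the cutting pattern with probability at least $1/e$. Hence, with overwhelming probability, for every $k\le n$ all level-$k$ stretches meeting $[-n,n]$ have length at most $n_k\log^2n$.

Put $\delta_k=2\log^2n\sum_{1\le j\le k}n_j$. Call a level-$k$ block interior if its $\delta_k$-neighbourhood lies in $I$. Its stretch and the next stretch then consist of interior level-$(k-1)$ blocks. By induction, interior blocks can be identified from $I$. The maximal interior blocks partition $I$. Those of level $k$ lie within $\delta_{k+1}+3n_{k+1}$ of the ends of $I$, so there are $O(M_{k+1}\log^2n)$ of them. ∎

The blocks form a tree, in which a level-$k$ block has between $M_k/3$ and $3M_k$ children. Almost surely every finite set lies in a block. For variables indexed by blocks, $a_{\le B}$ denotes those indexed by $B$ and its sub-blocks, and $a_{<B}$ omits $B$ itself. Any computation "in $B$" may use the sub-blocks of $B$ and the labels in $B$.

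A property of level-$k$ blocks is **very likely** if, given the tree, it fails with probability at most $C\exp(-2^{k/2})$, uniformly in the tree and the block. A block of length at least $g(n)$ has level at least a constant times $(\log n)^{1/4}$. Consequently:

> **(★)** With overwhelming probability, every block in $[-n,n]$ of length at least $g(n)$ has any given very likely property.

We next assign sites to blocks. Fix an integer $A$. Let $d_k=2^AM_k^\alpha$ if this is at most $M_k/6$, and $d_k=1$ otherwise. The site of a level-$0$ block is *spare* in that block. For a block of level $k\ge1$, the spare sites of its first $d_k$ children are its **spare sites**. The spare sites of its other children are its **slots**.

A level-$k$ block has $d_1\cdots d_k=o(n_k)$ spare sites. So almost surely every site is a slot of exactly one block. The number of slots is at least $d_1\cdots d_k\ge c_A2^{Ak}n_k^\alpha$, for some $c_A>0$. If $R\ge1/c_A$, the number $K_B$ of register bits in the slots of $B$ satisfies
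$$K_B\ge2^{Ak}n_k^\alpha\qquad(k\ge1).\tag{1}$$
The largest cost $\gamma_k$ of the spare set of a level-$k$ block satisfies $\gamma_k\le d_k\gamma_{k-1}+(3n_k)^\alpha$. Summing over children gives
$$\operatorname{cost}(\text{slots and spare sites of }B,\;B)\le3M_k\gamma_{k-1}\le2^{O(k)}n_k^\alpha.\tag{2}$$

## 4. The stack

Fix the tree. Let $(a_B)$ and $(b_B)$ be two families of finite-valued random variables. Assume that the collections $a_{\le B}$ for disjoint blocks are independent, and likewise for $b$. Define
$$\operatorname{push}(B)=-\log_2\mathbf P(a_B\mid a_{<B}),\qquad D_B=\log_2\mathbf P(b_{\le B})-\log_2\mathbf P(a_{\le B}).$$

**Lemma 7.** *There is a coupling of the two families, depending measurably and equivariantly on the tree and the laws, and a notion of decodable block, with these properties.*

1. *Whether $B$ is decodable, and if so the value of $b_{<B}$, can be computed from $a_{\le B}$ and the laws of $a_{\le B}$ and $b_{\le B}$.*
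2. *For $B$ of level $k\geq1$, the probability that $B$ is not decodable although*
$$\operatorname{push}(B)\ge2^k+4M_k\max_{B'\subsetneq B}|D_{B'}|\tag{3}$$
*is at most $4|B|2^{-2^k}$.*

*The same coupling has these properties with $a$ and $b$ interchanged.*

*Proof.* A finite probability vector partitions $[0,1)$ into consecutive intervals. The stack is a number $u\in[0,1)$. To *push* a symbol, apply the increasing affine map from $[0,1)$ onto that symbol's interval. To *pop*, output the symbol whose interval contains $u$, and apply the inverse map.

To process $B$, do the following in order:

- push $a_B$, using its conditional law given $a_{<B}$;
- process the children from left to right;
- pop $b_B$, using its conditional law given $b_{<B}$.

Start with $u$ uniform and independent of $a_{\le B}$. By induction on the operations, the stack, the $a$'s not yet pushed, and the $b$'s already popped are always independent. They have the uniform law and the prescribed laws, respectively.

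This gives a coupling of $a_{\le B}$ and $b_{\le B}$ whose restriction to each child is that child's coupling. These consistent couplings define the required one. Run backwards, the procedure has the same form with $a$ and $b$ interchanged and the order of children reversed.

Call $B$ decodable if all initial values of $u$ give the same $b_{<B}$. Property 1 is immediate.

Assume (3), and compose the affine maps actually used up to and including the pop of some $b_{B'}$, where $B'\subsetneq B$. The completed operations fill at most $\sum_{j\le k}3M_j\le4M_k$ maximal blocks $B''$, each contributing slope $2^{-D_{B''}}$. All other operations are pushes, including that of $a_B$. So the composition has slope at most $2^{-2^k}$.

It follows that all initial values give the same pops, unless the actual stack is within $2^{-2^k}$ of $0$ or $1$ just after one of them. There are at most $2|B|$ pops, and the stack is uniform after each. ∎

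**Proof of Proposition 5 for $r=1$.** Take $A=7$ and condition on the environment. At level $0$, let $a_B,b_B$ be the fillers. At higher levels, let them be the register bits in the slots of $B$. Lemma 7 gives a stationary joining.

Here $\operatorname{push}(B)=K_B$, and $D_{B'}$ is the difference of the two sums of filler informations over $B'$. Each is a sum of i.i.d. variables with an exponential moment, and the means agree. By Bernstein's inequality, very likely $|D_{B'}|\le2^{k+1}\sqrt{n_k}$ for all $B'\subset B$. By (1), decodability is very likely.

Partition $I$ as in Lemma 6. Blocks shorter than $g(n)$ cost at most $g(n)$ each. By (★), all the others are decodable, so their output is determined except at their slots and spare sites. Now (2) gives tameness. The reverse direction is the same. ∎

## 5. From protocols to isomorphisms

In this section and the next, $(r,\alpha)=(2,0)$. Consider two stationary processes with the same environment and with fair register bits independent of everything else. Denote their remaining symbols by $x_i$ and $y_i$.

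A **protocol** is a stationary joint law of the environment, $x$, $y$, and messages $w=(w_B)$ indexed by blocks of positive level, subject to the following requirement. Given the environment and $x$, the messages are generated from the bottom up with independent randomizations, and the law of $w_B$ is computed in $B$ from $(x_B,w_{<B})$. The same holds with $y$ in place of $x$.

A protocol is **efficient**, with constant $C_0\ge5$, if the following hold for level-$k$ blocks $B$, and also with $x,y$ interchanged.

- **(P1)** Given $(x_B,w_{<B})$, the message $w_B$ has at most $2^{H_k}$ possible values, where $H_k=2^{C_0k}$.
- **(P2)** An almost surely correct rule computes some of the symbols $y_i$, $i\in B$, from $(x_B,w_{\le B})$. Very likely it computes all but $H_k$ of them.
- **(P3)** Very likely, every block $B'\subset B$ satisfies
$$\left|\log_2\frac{\mathbf P(w_{\le B'}\mid x_{B'})}{\mathbf P(w_{\le B'}\mid y_{B'})}\right|\le H_k.$$

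**Lemma 8.** *If an efficient protocol exists and $R$ is large enough in terms of $C_0$, then the processes are tamely isomorphic by a map preserving the environment.*

*Proof.* Use slots with $A=C_0+10$.

*Step 1: writing the messages into the registers.* Given $x$, sample each $w_B$ from its own infinite source of fair bits. Read bits until the dyadic interval they define lies inside one interval of the conditional law of $w_B$. Call the bits read the string of $B$. By (P1), its length $\ell_B$ satisfies
$$\mathbf P(\ell_B>H_k+t\mid x,\text{ lower strings})\le2^{-t}\qquad(t=0,1,\dots).$$

At $B$, concatenate the bits passed up by its children, followed by the string of $B$. Let $T_B$ be the total length. Write as many of these bits as fit into the $K_B$ register positions in the slots of $B$. Pass up the remaining $e_B=(T_B-K_B)^+$ bits. Pad unused positions with independent fair bits, and call the resulting contents $a_B$.

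We claim that $\mathbf E2^{e_B/2}\le2$, given $x$ and the environment. If this holds for the children, then
$$\mathbf E2^{T_B/2}\le6\cdot2^{H_k/2+3M_k}\le2^{K_B/8},$$
which proves it for $B$. It also shows that very likely
$$T_B\le K_B/2,\qquad e_{B'}\le2^k\ \text{ for all }B'\subset B.\tag{4}$$

Read the registers with children before parents. Each string is met only after the strings of all its sub-blocks are complete. So $x$ and the bits already read determine whether the next bit is padding or the next bit of a particular source. Thus the registers are i.i.d. fair and independent of $x$ and the environment. When $e_B=0$, the pair $(x_B,a_{\le B})$ reveals this fact and determines $w_{\le B}$.

Construct $b_B$ and overflows $e'_B$ in the same way from $y$. Join the two constructions over the protocol's variables $(x,y,w)$.

*Step 2: coupling the registers.* Condition on the environment and $(x,y,w)$. The strings are now independent. So $(a_B)$ and $(b_B)$, with trivial variables at level $0$, satisfy the hypothesis of Lemma 7. Couple them by that lemma.

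If $a_{\le B}$ consists of $m$ bits, Bayes' formula gives
$$\mathbf P(a_{\le B}\mid x,y,w)=2^{-m}\,\frac{\mathbf P(w_{\le B}\mid x_B,a_{\le B})}{\mathbf P(w_{\le B}\mid x_B)}.\tag{5}$$
The numerator of the fraction lies in $[2^{-e_B},1]$, because $e_B$ further specified bits produce $w_{\le B}$. The analogous formula holds for $b$. By (P3) and (4), very likely $|D_{B'}|\le H_k+2^{k+1}$ for all $B'\subset B$.

Moreover, $\operatorname{push}(B)$ is at least the number of padding bits at $B$, which is very likely at least $K_B/2$. By (1), condition (3) is very likely. Hence so is decodability.

*Step 3: tameness.* Partition $I$ by Lemma 6 and discard blocks shorter than $g(n)$. In each remaining block $B$, by (★), (4) and (P2), the input determines $w_{\le B}$ and all but $g(n)^{O(1)}$ symbols of $y_B$.

Remove those exceptional sites. What remains is a union of $g(n)^{O(1)}$ blocks, since each removed site creates at most $4M_k$ maximal sub-blocks. Again discard those shorter than $g(n)$.

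In each remaining block $B'$ we know $x_{B'}$, $y_{B'}$ and $w_{\le B'}$. By (5) we therefore know both conditional laws. By (★), $B'$ is decodable. So its output is determined outside its slots and spare sites. The total cost is $g(n)^{O(1)}$. The reverse direction is the same. ∎

## 6. An efficient protocol

We now prove Proposition 5 for $r=2$. Fix a large level $k_0$, depending on the laws.

For $0\le j\le3n_{k_0}$, form a stationary process by using filler laws $\nu_c$ at the first $j$ sites of each level-$k_0$ block and $\mu_c$ elsewhere. These processes interpolate between the two given ones. By Lemmas 4 and 8, it suffices to find an efficient protocol, with absolute $C_0$, between consecutive ones.

We may thus assume that each level-$k_0$ block has at most one *active* site at which the filler laws differ. The symbols $x_i,y_i$ consist of the filler and the two coins. In this section, bounds $2^{O(k)}$ have absolute constants in the exponent and hold for all sufficiently large $k$.

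### 6.1. Pieces and splittings

Define **energy** as information divided by $\log((1-\rho)/\rho)$. Up to an additive constant, the energy of a coin is its value.

A **piece** is a pair $(\mu,\nu)$ of finite laws with real energies attached to their states. The first law describes some coordinates of $x$, and the second describes the same coordinates of $y$. In a product of pieces, states are independent and energies add. We may shift the energies on both sides by the same constant. Initially each filler and each coin is a piece.

A **splitting** is a convex decomposition
$$(\mu,\nu)=\sum_w\pi_w(\mu_w,\nu_w).$$
To *announce* $w$, the first side samples it with probability $\pi_w\mu_w(x)/\mu(x)$, and the second with probability $\pi_w\nu_w(y)/\nu(y)$. On both sides $w$ has law $\pi$, and the conditional laws form the piece $(\mu_w,\nu_w)$. States keep their energies.

The message $w_B$ will be the list of announcements made at $B$. Each splitting is chosen by a fixed rule from the data in $B$ and earlier announcements there. Hence both sides generate the same law of $w$.

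If the energy of a piece has the same law on both sides, we can **settle** it: couple the states with equal energies and announce both. When the two laws are identical we use the identity coupling. Settled pieces are dropped. The energy difference between $x_B$ and $y_B$ is always the sum of the energy differences of the remaining pieces.

Write $[W]=\{0,\dots,W-1\}$ and $\nabla f(t)=f(t)-f(t-1)$. Besides unused coins, a block passes two kinds of pieces to its parent.

- One **remainder**, whose two energies have equal means and equal variances. It has a *load* $L$: all its energies lie in a common interval of length $L$, and each side has at most $2^L$ states. Loads add under products.
- Some **jobs**. A job has states $t\in[W]$ with energy $t$. Its first law is uniform. Its second has density $1+\nabla^3\phi$ relative to the uniform law, where $\phi$ is supported in $[W-3]$. The *level* of a job is the level at which it was created.

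A level-$k_0$ block passes up no jobs. Its remainder is its active filler, or is trivial if there is none. Its load can be chosen to be at least $1$ and to have an exponential moment, uniformly in $k_0$.

At every higher block we perform the operations of §6.2 and §6.4.

### 6.2. Reducing the remainder

Assign hard coins to blocks by the slot construction with $A=50$. Let $B$ have level $k>k_0$, and let $(\mu,\nu)$ be the product of its children's remainders.

If the load exceeds $2^{6k}$, pass this product up unchanged. Otherwise put $W=2^{6k}+5$ and shift its energies $\mathcal E$ into $[2,W-3]$.

For $\xi=m+\vartheta$ with $m\in\mathbb Z$ and $|\vartheta|\le\frac12$, define a law $\kappa_\xi$ by
$$\kappa_\xi(m\pm1)=\tfrac12(\tfrac12\pm\vartheta)^2,\qquad\kappa_\xi(m)=\tfrac34-\vartheta^2.$$
It has mean $\xi$ and variance $1/4$. Therefore
$$\Gamma=\sum_x\mu(x)\kappa_{\mathcal E(x)},\qquad\Delta=\sum_y\nu(y)\kappa_{\mathcal E(y)}$$
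are laws on $[W]$ with equal means and variances.

An *attempt* uses a fresh batch of $W^2$ hard coins. Announce a uniformly random ordering of the batch in which the ones come first. The ordering is independent of the number of ones, so the batch becomes a piece $(\beta,\beta)$ with $\beta$ binomial.

By the local limit theorem, after a shift we have $\beta\ge c_1U$, where $U$ is uniform on $[W]$ and $c_1=c_1(\rho)>0$. With $p=W^{-4}$, split
$$(\beta,\beta)=c_1p\,(\Delta,\Gamma)+\frac{c_1}2\,\big(U,\;U+2p(\Delta-\Gamma)\big)+(\beta',\beta'),\tag{6}$$
where $\beta'=\beta-\frac{c_1}2U-c_1p\Delta\ge0$. Settle the third outcome.

The second outcome is a job, called a *hard job*, with
$$\phi(t)=2pW\sum_{s\le t}\binom{t-s+2}{2}(\Delta-\Gamma)(s).$$
Indeed, equality of the moments of orders $0,1,2$ gives $\phi(t)=0$ for $t\ge W-3$. Also $\|\phi\|_\infty\le1/W$. Pass this job to the parent.

The first outcome is a *success*. Multiply it by the remainder and split again:
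$$(\mu\otimes\Delta,\;\nu\otimes\Gamma)=\sum_{x,y}\mu(x)\nu(y)\,\big(\delta_x\otimes\kappa_{\mathcal E(y)},\;\delta_y\otimes\kappa_{\mathcal E(x)}\big).$$
In each summand both energies have mean $\mathcal E(x)+\mathcal E(y)$ and variance $1/4$. Each takes at most three values, all within $3/2$ of the mean. This is the new remainder, with load $3$.

Make attempts until one succeeds or $2^{36k}$ have been made. If all fail, pass up the old remainder. For large $k_0$ there are enough hard coins, and all attempts fail with probability at most $\exp(-2^{6k})$.

### 6.3. Ladders of soft coins

At level $1$, split each soft coin as
$$\operatorname{Ber}(\rho)=2\rho\operatorname{Ber}(\tfrac12)+(1-2\rho)\delta_0,$$
and announce whether it is *fair* or fixed at zero.

The *reserve* of a site is its soft coin. For a block of positive level, its **segment** is the reserve of its last child, and its **reserve** is the union of the other children's reserves. Each reserve contains at least a fraction $\prod_j(1-3/M_j)>0$ of the soft coins of its block.

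We use the parenthesis chain decomposition [GK] on the word formed by the fair coins of a segment. Match zeros with later ones, as opening and closing parentheses. The unmatched letters read $1\cdots10\cdots0$. Moving up a chain changes the first unmatched $0$ to $1$, and moving down changes the last unmatched $1$ to $0$. This partitions $\{0,1\}^m$ into $\binom m{\lfloor m/2\rfloor}$ chains.

Consider the walk with steps $+1$ for ones and $-1$ for zeros. The two changeable letters are the step leaving its last maximum and the step arriving at its first maximum. If such a step lies in a consecutive subword, it has the same description in that subword. Hence:

> **(L)** If two words are equal or adjacent in a chain, then any consecutive subword of the first determines the corresponding subword of the second, except at two identifiable positions at most.

Set
$$\varepsilon_k=\frac1{64M_k},\qquad W_k=2^{k^2-29k},\qquad J_k=\Big\lfloor\frac{n_k}{6\cdot2^{42k}\,n_{k-40}}\Big\rfloor\asymp2^{118k}.$$
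A block of level $k>k_0$ owns the segments of its sub-blocks of level $k-40$. From these it forms $2^{42k}$ disjoint **baths**, each consisting of $2J_k$ segments. Each segment has size comparable to $n_{k-41}\asymp2^{-164k}n_k$.

A **ladder** is a sequence $(\gamma_t)_{t\in[W_k]}$ of configurations of a bath with two properties:

- the energy increases by one at each step;
- if $|t-t'|\le J_k$, then in every segment $\gamma_t$ and $\gamma_{t'}$ are equal or adjacent in a chain.

**Lemma 9.** *The law of a bath is a mixture of uniform laws on ladders and a residual part. The mass of the residual part, averaged over the level-$1$ announcements, is at most $\varepsilon_k$. At most $W_kn_k^{2J_k}$ of the ladders used pass through any one configuration.*

*Proof.* Write $J=J_k$ and $W=W_k$. Condition on the chain in each segment. The positions in these chains are independent and uniform. If a segment has $m$ fair coins, the size $F$ of its chain satisfies
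$$\mathbf E[F^{-1}\mid m]=2^{-m}\binom m{\lfloor m/2\rfloor}\le(m+1)^{-1/2}.$$
Thus $\mathbf EF^{-1}\le Cn_{k-41}^{-1/2}$.

Pair the segments. In pair $i$ the two positions are uniform on a rectangle $[F_i]\times[F_i']$. Let $s_i$ be their sum, with law $\pi_i$. Given $s_i=s$, the first position is uniform on an integer interval $[l(s),l'(s)]$. Represent it as
$$\big\lfloor(1-u_i)\,l(s)+u_i\,(l'(s)+1)\big\rfloor,$$
with $u_i$ independent and uniform on $[0,1)$. Both $l$ and $l'$ have increments in $\{0,1\}$. So for fixed $u_i$, increasing $s_i$ by one moves exactly one segment one step up its chain. As $u_i$ varies, at most $n_k^2$ different maps occur. Condition on all the $u_i$.

Let $\pi=\bigotimes_i\pi_i$. Define $v_0=0,v_1,\ldots\in\mathbb Z^J$ by adding the coordinate vectors in cyclic order. Give the path $(s+v_t)_{t\in[W]}$ the weight
$$\omega(s)=\min_{t\in[W]}\pi(s+v_t).$$
Every path of positive weight is a ladder. The mixture of their uniform laws is dominated by $\pi$, since $W^{-1}\sum_t\omega(z-v_t)\le\pi(z)$. The bound on the number of ladders follows too.

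Divide a path into periods of length $J$. The residual mass is then bounded by
$$\sum_s(\pi(s)-\omega(s))\le\lceil W/J\rceil\;\mathbf E\max_{i\le J}(1-Z_i)^+,\qquad Z_i=\frac{\pi(s+v_i)}{\pi(s)},\quad s\sim\pi.$$
Put $\tau_i=\mathbf E\sqrt{Z_i}$ and $\tau=\tau_J$. The sequence $F_iF_i'\pi_i(s)$ rises from zero in unit steps, stays constant, and falls in unit steps. Hence
$$1-\tau\le\sum_i\frac12\sum_s\Big(\sqrt{\pi_i(s+1)}-\sqrt{\pi_i(s)}\Big)^2\le\sum_i\frac{1+\log n_k}{F_iF_i'}.$$
If $\tau>0$, then $Y_i=\sqrt{Z_i}/\tau_i$ is a mean-one martingale with $\mathbf EY_J^2\le\tau^{-2}$. Also $(1-Z_i)^+\le2(1-\tau)+2\tau|1-Y_i|$. Doob's inequality gives
$$\mathbf E\max_{i\le J}(1-Z_i)^+\le2(1-\tau)+4\sqrt{1-\tau^2}\le8\sqrt{1-\tau}.$$
This bound is trivial if $\tau=0$.

Finally average over the independent segments. The residual mass is at most
$$C\,\frac WJ\sqrt{\frac{Jk^2}{n_{k-41}}}\le C'k\,2^{-6k}\le\varepsilon_k$$
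when $k_0$ is large. ∎

### 6.4. Cancelling jobs

Put $V_k=2^{k^2-35k}$. By rescaling a smooth cutoff, choose $\chi_k:\mathbb Z\to[0,1]$ supported in $[W_k-3]$ and equal to $1$ on all but an $\varepsilon_k$ fraction of $[W_k]$, with
$$|\nabla\chi_k|\le V_k^{-1},\qquad|\nabla^3\chi_k|\le V_k^{-3}.$$
This is possible because $V_k=o(\varepsilon_kW_k)$.

If a block of level $k>k_0$ receives more than $2^{42k}$ jobs from its children, it passes them all up. Otherwise it *serves* each job with a separate bath, as follows.

Split the bath by Lemma 9, identically on both sides. In the residual case, settle the bath and pass the job up. Otherwise the bath is now a uniform position $t'\in[W_k]$ on an announced ladder.

Write $\varepsilon=\varepsilon_k$, $\chi=\chi_k(t')$ and $\phi=\phi(t)$, and put
$$m=\varepsilon+(1-2\varepsilon)\chi,\qquad f=\chi\,\nabla^3\phi-\phi\,\nabla^3\chi.$$
Relative to the uniform law of $(t,t')$, the product of the job and the ladder has densities $1$ and $1+\nabla^3\phi$. Split it according to the following table, whose columns sum to these densities.

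| Outcome | First density | Second density |
|---|---|---|
| Transfer | $\varepsilon$ | $\varepsilon+\phi\,\nabla^3\chi$ |
| Retry | $(1-\chi)(1-2\varepsilon)$ | $(1-\chi)(1-2\varepsilon+\nabla^3\phi)$ |
| Cancel | $m$ | $m+f$ |

*Transfer.* The two $t$-marginals agree, so announce $t$. What remains is a *soft job* of level $k$ on the ladder, with function $\phi(t)\chi_k/\varepsilon_k$. Pass it up.

*Retry.* The two $t'$-marginals agree, so announce $t'$. Pass up the old job, whose function is now $\phi/(1-2\varepsilon_k)$.

*Cancel.* The function $f$ sums to zero on every line $t+t'=\text{const}$, because $\chi_k*\nabla^3\phi=\phi*\nabla^3\chi_k$. So the two energy laws agree. Settle the piece using the monotone coupling on each line.

**Lemma 10.** *All densities in the table are nonnegative. When a job of level $l$ is cancelled, the two values of $t$ differ by at most $2^{98l}$, and so do the two values of $t'$.*

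*Proof.* Retries multiply $\|\phi\|_\infty$ by at most $\prod_{j>k_0}(1-2\varepsilon_j)^{-1}\le2$ in total. So a hard job has $\|\nabla^3\phi\|_\infty\le16/W\le\frac12$. For a soft job of level $l$, the function $\phi$ is a multiple of $\chi_l$, and
$$\|\phi\|_\infty\le2\prod_{j\le l}\varepsilon_j^{-1}=2^{6l+1}n_l,\qquad\|\nabla^3\phi\|_\infty\le\|\phi\|_\infty V_l^{-3}\le2^{111l+1-l^2}.$$
In both cases $|\nabla^3\phi|\le\frac12$ and $|\phi\nabla^3\chi_k|\le\varepsilon_k$ when $k_0$ is large. This proves nonnegativity.

A hard job has only $2^{6l}+5$ states, so its displacement bound is immediate.

For a soft job we use $m\ge\max(\varepsilon_k,\chi/2)$, and the fact that $\varepsilon_jV_j$ and $\varepsilon_jV_j^3$ increase for $j>k_0$. On any line $t+t'=\text{const}$,
$$\frac{|f|}m\le\frac{2\|\phi\|_\infty}{\varepsilon_lV_l^3}\le2^{116l-l^2},\qquad\frac{\max m}{\min m}\le1+\frac{W_l}{\varepsilon_lV_l}\le2^{11l}.$$
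The line has at most $W_l$ points. So every partial sum of $f$ along it has absolute value at most
$$W_l\,2^{116l-l^2}\,2^{11l}\min m=2^{98l}\min m.$$
The cumulative sum of $m$ grows by at least $\min m$ at each point. The monotone coupling therefore moves by at most $2^{98l}$ points. ∎

At the end of its operations, each block of level $k>k_0$ settles the hard coins and segments that it owns and has not used. At level $k_0$ we settle the inactive fillers, the hard coins assigned to levels at most $k_0$, and the segments of blocks of level at most $k_0-40$. This completes the definition of the messages.

### 6.5. Few pieces survive

Let $L_B$ be the load of the remainder passed up by $B$, and $Q_B$ the number of jobs passed up.

**Lemma 11.** *Given the tree, every block of level $k\ge k_0$ satisfies*
$$\mathbf E\exp(2^{-k}L_B)\le e,\qquad\mathbf E\exp(2^{-37k}Q_B)\le e.$$

*Proof.* For $k=k_0$ we have $Q_B=0$, and the first bound holds when $k_0$ is large. We proceed by induction. Given the tree, different children are independent.

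Let $\Sigma$ be the total incoming load. Then $\mathbf E\exp(2^{1-k}\Sigma)\le e^{3M_k}$. Distinguishing success, failure of all attempts, and $\Sigma>2^{6k}$ gives
$$\mathbf E\exp(2^{-k}L_B)\le\exp(3\cdot2^{-k})+\exp(2^{5k}-2^{6k})+\exp(3M_k-2^{5k})\le e.$$

Now let $\Sigma$ be the number of incoming jobs, and put $\lambda=2^{-37k}$. A served job results in an outgoing job only after a residual bath, a transfer or a retry. This has probability at most $3\varepsilon_k$, independently for different jobs. Here we may average over the level-$1$ announcements in the baths, because they have not influenced the incoming jobs.

The number $S$ of these outgoing jobs therefore satisfies $\mathbf E[e^{\lambda S}\mid\Sigma]\le e^{6\varepsilon_k\lambda\Sigma}$ when $\Sigma\le2^{42k}$. At most $2^{36k}$ hard jobs are created at $B$. By Jensen's inequality and the induction hypothesis,
$$\mathbf Ee^{\lambda Q_B}\le\exp(2^{-k})\Big(e^{18\varepsilon_kM_k}+\exp(3M_k-2^{5k})\Big)\le e,$$
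since $18\varepsilon_kM_k=9/32$. ∎

By these estimates and Borel–Cantelli, all but finitely many ancestors of any site reduce their remainder successfully and serve all their incoming jobs. Each service has survival probability at most $3\varepsilon_k$. Thus almost surely the state of every remainder and every job is eventually announced.

Consequently $w$ fixes all coordinates of $x$ and $y$, except fair soft coins that never belong to a segment. Given $w$, these are i.i.d. fair on both sides, and we set them equal. This defines a protocol.

By Lemma 10, the two positions on any level-$k$ ladder differ by at most $2^{98k}\le J_k$. So, **almost surely, the two words in every segment are equal or adjacent in a chain.**

### 6.6. Verification of efficiency

**(P1).** A level-$1$ message has at most $2^{12}$ values. Settling by the identity coupling is deterministic given either side. At level $k>k_0$ there are $2^{O(k)}$ other announcements. Given either side, each has at most $\exp(2^{O(k)})$ values. For ladders this is the last assertion of Lemma 9.

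**(P2).** By Lemma 11, very likely
$$L_{B'}\le2^{2k},\qquad Q_{B'}\le2^{38k}\tag{7}$$
for all $B'\subset B$ of level at least $k_0$. The coordinates in $B$ not fixed by $w_{\le B}$ are then of two types.

1. Fillers and hard coins in the remainder, in hard jobs, or at spare sites. There are $2^{O(k)}$ of them.
2. Soft coins in the baths of outgoing soft jobs, in segments of sub-blocks of level greater than $k-40$, or in the reserve of $B$. They form $2^{O(k)}$ segments and one reserve.

The reserve is either a consecutive part of a single segment or is never used. By (L), in each set of the second type the coins of $x$ determine all but two of the coins of $y$. This proves (P2).

**(P3).** For levels below $k_0$ the ratio is bounded above and below by constants. Otherwise Bayes' formula gives
$$\frac{\mathbf P(w_{\le B'}\mid x_{B'})}{\mathbf P(w_{\le B'}\mid y_{B'})}=\frac{\mathbf P(x_{B'}\mid w_{\le B'})}{\mathbf P(y_{B'}\mid w_{\le B'})}\cdot\frac{\mathbf P(y_{B'})}{\mathbf P(x_{B'})}.$$

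The logarithm of the second factor is a constant times the energy difference. The remainder contributes at most $L_{B'}$ to this difference, and each job at most $2^{98k}$. Each spare hard coin, unused segment or reserve contributes at most $1$. Under (7) the total is $2^{O(k)}$.

In the first factor, unused fair soft coins contribute equally to numerator and denominator. Under (7), the other pieces have at most $T=\exp(2^{O(k)})$ joint states on each side. The actual state has conditional probability below $2^{-2^k}/T$ with probability at most $2^{-2^k}$. A union bound over $B'\subset B$ proves (P3).

These arguments apply equally with $x$ and $y$ interchanged, and the constants in the exponents are absolute. Proposition 5 follows. ∎

## 7. Markov chains

It remains to put Markov chains into the form required by Proposition 5. As in [AJR, KS2], we use intermediate processes. Our colouring of renewals is related to the argument of [AS], but we must also match information moments.

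First consider the degenerate cases. If $h=0$, both chains have one state.

If $r=2$ and $\sigma^2=0$, regeneration at a state shows that every closed path of length $\ell$ has probability $e^{-h\ell}$. Both chains are then the measures of maximal entropy on mixing shifts of finite type. By the Adler–Marcus theorem [AM; LM, Chapter 9], such shifts of equal entropy have a common mixing finite-type extension through almost invertible block codes. These codes are isomorphisms for the measures of maximal entropy. Their inverses are determined between occurrences of a fixed magic word, so their radii have exponential tails. Lemma 4 finishes this case.

From now on assume $h>0$, and $\sigma^2>0$ if $r=2$.

### 7.1. Loop systems

A **loop system** is a countable probability space of loops. A loop consists of a length $\ell\ge1$, an independent kit, and a filler. We require that the length have an exponential moment. We also require that, given $\ell$, the filler law have all its atoms at least $e^{-C\ell}$.

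Its *loop process* is the stationary concatenation of independent loops. The symbol at a site records the loop covering it and the position within that loop.

Let $\psi(\lambda)=h\lambda$ if $r=1$, and $\psi(\lambda)=h\lambda+\sigma^2\lambda^2/2$ if $r=2$. Give a loop or path of probability $P$ and length $\ell$ the *weight* $P^{1-\lambda}e^{-\ell\psi(\lambda)}$. Let $f_\ell(\lambda)$ be the total weight of loops of length $\ell$, and let $f(z)=\sum f_\ell z^\ell$. Write $\equiv$ for equality modulo $\lambda^{r+1}$, coefficientwise in $z$.

**Lemma 12.** *Two loop systems with the same kit law and with $f\equiv\tilde f$ have tamely isomorphic loop processes.*

*Proof.* The hypothesis says that the length laws agree and that, given the length, the informations have the same first $r$ moments. Removing the independent kits preserves this. Apply Proposition 5 with the lengths as labels, and replace each loop by its image.

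In the loop process, the loop at the origin is size-biased. By Cauchy–Schwarz, this preserves overwhelming probability. With overwhelming probability all loops meeting $[-n,n]$ have length at most $\log^2n$. Passing from loops to sites then multiplies costs by at most $\log^2n$. ∎

**Lemma 13.** *For every $\eta>0$, the chain $X$ is tamely isomorphic to a loop process with $f(1)\equiv1$ and*
$$f_\ell(\lambda)=C(\lambda)\,\zeta(\lambda)^\ell\,(1+o(1))\qquad(\ell\to\infty),$$
*uniformly for complex $\lambda$ near $0$. Here $C$ and $\zeta$ are analytic and nonzero, $0<\zeta(0)<1$, and the Taylor coefficients of $\log\zeta$ up to order $r$ have modulus at most $\eta$.*

*Proof.* Fix a state. Since $h>0$, it has two distinct first-return paths $a,b$. The paths $ab$ and $ba$ have equal length and probability, so a choice between them encodes a fair bit.

If $\sigma^2>0$, there are two closed paths at this state with equal length and different probabilities. Otherwise, comparing powers of closed paths would show that information is proportional to length, forcing $\sigma^2=0$. A choice between these two paths encodes a biased coin.

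By concatenation we obtain a set of closed paths $v$ of one length whose normalized probabilities form a kit. Call the words $a^mb\,v\,b$ *markers*, where $m$ exceeds the number of first-return paths in every $v$. Two occurrences of markers cannot share an edge.

Cut $X$ at the starts of markers. This gives independent loops, each consisting of a marker and an independent marker-free closed path. They form a loop system. The recoding has exponential tails, so it is tame.

Let $G(z)$ be the weighted generating function of all closed paths at the state, and $u(z)$ that of the markers. If $F$ counts marker-free closed paths, then $G=F/(1-uF)$ and $f=uF$. Hence $f=uG/(1+uG)$.

The Perron eigenvalue of $(P_{ij}^{1-\lambda})$, where $P$ is the transition matrix, is $\exp(h\lambda+\sigma^2\lambda^2/2+O(\lambda^3))$. By Perron–Frobenius theory and analytic perturbation,
$$G=\frac{\Phi(z,\lambda)}{1-\Lambda(\lambda)z},\qquad\text{and so}\qquad f=\frac{u\Phi}{1-\Lambda z+u\Phi}.$$
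Here $\Lambda\equiv1$, $\Phi(1,0)>0$, and $\Phi$ is analytic for $|z|<1+\delta$ and small $\lambda$. In particular $f(1)\equiv1$.

After shrinking this domain, $u\to0$ uniformly as $m\to\infty$. By Rouché's theorem, for large $m$ the function $f$ has exactly one pole $1/\zeta(\lambda)$ in a fixed disc of radius greater than $1$. The pole is simple, and $\zeta\to\Lambda$ uniformly near $\lambda=0$. This gives the asymptotics and the bounds on $\log\zeta$. Finally $\zeta(0)<1$, because $\sum f_\ell(0)=1$. ∎

### 7.2. A common length law

**Lemma 14.** *Fix $c>0$. If $H$ is large and $cH\le V\le H/c$, there is a finite law with entropy $H$, information variance $V$, and all atoms at least $e^{-CH}$, where $C=C(c)$.*

*Proof.* Let $\mathsf h(p)$ and $\mathsf v(p)$ be the entropy and information variance of a coin of bias $p$. Choose $p_0$ so small that on $(0,p_0]$ both functions increase and $\mathsf h\le c\,\mathsf v/2$.

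Put $m=\lceil V/\mathsf v(p_0)\rceil$. For $q\in[\frac14,\frac12]$, define $p(q)\le p_0$ by $m\mathsf v(p(q))+\mathsf v(q)=V$. For large $H$ we have $p(q)\ge p_0/2$.

The continuous function $S(q)=m\mathsf h(p(q))+\mathsf h(q)$ is at most $H/2+1$, and $S(\frac12)-S(\frac14)>0.1$. So for large $H$ there are $q$ and an integer $D$ with $S(q)+\log D=H$. Take the product of $m$ coins of bias $p(q)$, one coin of bias $q$, and the uniform law on $D$ points. ∎

**Lemma 15.** *For every sufficiently large $L$, the chain $X$ is tamely isomorphic to a loop process whose generating function is*
$$\equiv\frac{\epsilon z^L}{1-z+\epsilon z^L},\qquad\epsilon=e^{-hL/2}.$$
*If $r=2$, the kit can be taken to have $\rho=1/3$.*

*Proof.* Apply Lemma 13 with $\eta\le h/10$, and also $\eta\le\sigma^2/10$ if $r=2$. Define
$$f^1_\ell=\epsilon\sum_{j>\ell-L}f_j\quad(\ell\ge L),\qquad f_\ell^1=0\quad(\ell<L),\qquad f^0_\ell=f_\ell-f^1_\ell.$$
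In the next two displays, $O(1)$ refers to Taylor coefficients up to order $r$, uniformly for $\ell\ge L$ and large $L$. Lemma 13 gives
$$\log f_\ell^1=-hL/2+(\ell-L)\log\zeta+O(1).$$
So the coefficients of $f_\ell^1/f_\ell$ up to order $r$ tend to zero as $L\to\infty$, uniformly in $\ell$. Therefore $f_\ell^0(0)>0$ and
$$\log f^0_\ell=\ell\log\zeta+O(1).$$

A family of loops of length $\ell$ has total weight $\equiv F(\lambda)$ exactly when its total probability is $F(0)$ and its normalized law has entropy
$$h\ell+\log F(0)+(\log F)'(0)$$
and, if $r=2$, information variance
$$\sigma^2\ell+(\log F)''(0).$$
For $F=f_\ell^0$ or $f_\ell^1$, with $\ell\ge L$ and $L$ large, these numbers lie in $[h\ell/4,\,2h\ell]$ and $[\sigma^2\ell/2,\,2\sigma^2\ell]$ respectively. Lemma 14 realizes them, even after subtracting the contributions of one or two kits. When $r=1$, use that lemma with $V=H$.

We can thus build a loop system with *blue* loops of total weight $\equiv f_\ell^0$ and *red* loops of total weight $\equiv f_\ell^1$. For $\ell<L$ we keep the original loops and colour them blue. Every loop contains the original kit. Every red filler also contains a second independent kit, with $\rho=1/3$ if $r=2$. By Lemma 12, this loop process is tamely isomorphic to $X$.

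Now regard a red loop together with the following run of blue loops as a single loop, whose kit is the second kit of the red loop. The new lengths have an exponential moment, and each new loop of length $\ell$ has probability at least $e^{-C\ell}$. So this is a loop system, and the regrouping is tame.

Since $f(1)\equiv1$, we have $f^1(z)\equiv\epsilon z^L(1-f(z))/(1-z)$. The new generating function is therefore
$$\equiv\frac{f^1}{1-f^0}=\frac{f^1}{1-f+f^1}\equiv\frac{\epsilon z^L}{1-z+\epsilon z^L}.\qquad∎$$

**Proof of Theorem 1.** Under the hypothesis of the relevant part, $X$ and $Y$ have the same function $\psi$. Apply Lemma 15 to both, with the same $L$. By Lemma 12 the resulting loop processes are tamely isomorphic. By Lemma 4 so are $X$ and $Y$, and the stated tail bounds follow. ∎
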